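\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Ricci flow with surgery along generalized cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Ricci flow with surgery that cuts along generalized cylinders $\R^j\times S^{n-j}$, and not only along necks $\R\times S^{n-1}$. We deduce that for $n\geq 100(k+1)$ a closed $n$-manifold carries a metric of positive scalar curvature with $|\Rm|^2<\frac{2}{n-k-2}|\Ric|^2$ if and only if it bounds an orbifold built from handles of index at most $k$. The pinching constant is sharp, and for $k\geq 2$ every finitely presented group occurs as a fundamental group. The proof uses one surgery scale for each index and needs no classification of ancient solutions.
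\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to construct a Ricci flow with surgery that removes handles of higher index. Our starting point is the work of Buzano, Haslhofer and Hershkovits \cite{BHH1,BHH2}, an extrinsic counterpart of Marques' application of Ricci flow in \cite{Marques}. They use mean curvature flow with surgery to deform any two-convex domain into a marble graph, that is, into balls joined by thin strings. A marble graph has only handles of index $0$ and $1$, so the products $S^j\times S^{n-j}$ with $2\leq j\leq n-2$ lie outside their theory. This reflects the fact that the flows of \cite{HS,BH,HK} cut only along necks $\R\times S^{n-1}$.

For mean curvature flow, this restriction was recently lifted by Sz\'ekelyhidi \cite{Sz}, who perturbs any mean-convex flow so that it passes through nondegenerate singularities only; see also \cite{BSW,DHS}. The Ricci flows with surgery of \cite{Ha97,P2,CTZ,Brendle} have the same restriction, and in higher dimensions no weak Ricci flow is available that one could perturb.

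Here, we consider Riemannian $n$-manifolds with scalar curvature $R>0$ and the scale invariant function
\begin{equation}
\sigma=n-1-\frac{2|\Ric|^2}{|\Rm|^2},\qquad\text{where } |\Rm|^2=R_{abcd}R^{abcd}.
\end{equation}
This function is nonnegative, and it equals $j$ on the round cylinder $\R^j\times S^{n-j}$. Given an integer $k\geq 0$, we call a metric \emph{$k$-pinched} if $R>0$ and $\sigma<k+1$, that is, if
\begin{equation}\label{eq_pinched}
R>0\qquad\text{and}\qquad |\Rm|^2<\frac{2}{n-k-2}\,|\Ric|^2 .
\end{equation}
An \emph{orbifold handle of index $j$} is a quotient $(D^j\times D^{n-j+1})/\Gamma$ by a finite group $\Gamma\subset O(j)\times O(n-j+1)$. It is attached along $(S^{j-1}\times D^{n-j+1})/\Gamma$. An \emph{orbifold $k$-handlebody} is obtained from the empty set by attaching finitely many such handles of index at most $k$, in any order.

\begin{theorem}\label{thm_main}
Let $n\geq 100(k+1)$ and let $M$ be a closed $n$-manifold.
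\begin{enumerate}[(a)]
\item Every $k$-pinched metric on $M$ is the initial condition of a Ricci flow with surgery that stays $k$-pinched and becomes extinct after finitely many surgeries. Each surgery is performed on a region close to a finite quotient of a round cylinder $\R^j\times S^{n-j}$ with $0\leq j\leq k$.
\item $M$ carries a $k$-pinched metric if and only if it is diffeomorphic to the boundary of an orbifold $k$-handlebody.
\end{enumerate}
\end{theorem}

A precise form of (a) is given in Theorem \ref{thm_flow}.

\begin{corollary}\label{cor_main}
Let $n\geq 100(k+1)$. A closed $k$-pinched $n$-manifold has Betti numbers $b_i=0$ for $k<i<n-k$, and rational Pontryagin classes $p_i=0$ for $4i>k$. If $k\geq 2$, every finitely presented group is the fundamental group of such a manifold.
\end{corollary}

In particular, for $j\leq n/2$ the product $S^j\times S^{n-j}$ has a $k$-pinched metric exactly if $j\leq k$. The constant in \eqref{eq_pinched} is sharp, since $T^{k+1}\times S^{n-k-1}$ satisfies $\sigma=k+1$ and $b_{k+1}\neq 0$. Orbifold handles cannot be avoided, as $\R P^n$ shows. The factor $100$ comes from crude estimates in Proposition \ref{prop_reaction}, and we have not determined the optimal range of dimensions.

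For $k=0$, Theorem \ref{thm_main} is a differentiable sphere theorem of the kind proved by Huisken \cite{Huisken} and Margerin \cite{Margerin}. For $k=1$, the conclusion is of the kind known for positive isotropic curvature \cite{Ha97,CTZ,Brendle}. The main content lies in the case $k\geq 2$, where to our knowledge no Ricci flow with surgery was known. We make no claim to the curvature condition itself. As far as we know it goes back to unpublished work of B\"ohm and Wilking on invariant cones in high dimensions, compare \cite{Wilking,Beitz}, and we prove what we need about it. The construction of metrics in (b) is that of Gromov--Lawson \cite{GL} and Hoelzel \cite{Hoelzel}.

We now describe the proof. We fix scales $r_k\gg r_{k-1}\gg\dots\gg r_0$. Whenever a sufficiently precise cylinder $\R^j\times S^{n-j}$ of radius $r_j$ appears, we cut out a single piece $D^j\times S^{n-j}$ of bounded size and cap off the hole. We make no attempt to remove the whole region of high curvature, whose shape we never need to understand.

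A surgery of index $j$ does not lower the maximum of the curvature. Its effect is to lower $\sigma$. We show in Section \ref{sec_prelim} that $\sigma$ obeys a strong maximum principle whose only equality cases are the cylinders. Suppose that $\sigma\leq j+1-\eta$ below the scale $r_{j+1}$. Then $\sigma\leq j+o(1)$ at much smaller scales. At a point of scale somewhat below $r_j$ with $\sigma$ close to $j$, the past of the flow would have to be a cylinder without holes, and such a cylinder would already have been cut. Hence $\sigma\leq j-\eta'$ below the scale $r_j$. Since $\sigma\geq 0$, after $k+1$ steps we find that there are no points below the scale $r_0$ at all.

This argument is carried out in Section \ref{sec_flow}. The use of an extremal blow-up sequence follows White \cite{White} and Haslhofer--Kleiner \cite{HK}, and the derivative estimates come from the maximum principle as in \cite{Ha82,HS}. To prove noncollapsing through surgeries at several scales, we add to Perelman's entropy \cite{P1} a potential that pays for the cutoff errors; see \cite{Zhang} for a different treatment of the entropy through surgeries in dimension three. The topological conclusions are drawn in Section \ref{sec_top}.

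\section{Preliminaries}\label{sec_prelim}

In this section we prove the maximum principle for $\sigma$ and describe the surgery. Throughout the article, $n\geq 100(k+1)$. All orbifolds are effective. Short time existence, the continuation of flows with bounded curvature, maximum principles, Shi's estimates and Perelman's entropy formula hold on closed orbifolds as they do on manifolds, see \cite{KL,CTZ}. We write $\Box=\partial_t-\Delta$.

We view algebraic curvature tensors $K$ as operators on $\Lambda^2\R^n$, the unit sphere corresponding to the identity. We denote by $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ the Hilbert--Schmidt product and norm, so that $|\Rm|=2\|\Rm\|$ and $|\Ric|=\|\Ric\|$. For symmetric endomorphisms $A,B$ of $\R^n$ let $(A\wedge B)(v\wedge w)=\frac12(Av\wedge Bw+Bv\wedge Aw)$. In evolving orthonormal frames, Ricci flow satisfies $\Box\Rm=2Q(\Rm)$, where
\[
Q(K)_{abcd}=\tfrac12K_{abpq}K_{cdpq}+K_{apcq}K_{bpdq}-K_{apdq}K_{bpcq}.
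\]
The Cauchy--Schwarz inequality gives the dimension independent bounds
\begin{equation}\label{eq_norms}
\|A\wedge B\|\leq\|A\|\|B\|,\qquad \|Q(K)\|\leq 5\|K\|^2 .
\end{equation}
We recall that $\Ric(Q(K))_{ac}=K_{abcd}\Ric(K)_{bd}$ and that the trilinear form associated to $Q$ is symmetric, see \cite{Huisken,BW}. Thus
\begin{gather}
\ip{K}{A\wedge\id}=\tfrac12\ip{\Ric(K)}{A},\qquad \ip{Q(K)}{A\wedge\id}=\ip{K}{A\wedge\Ric(K)},\label{eq_traces}\\
\ip{Q(K+K')}{K+K'}=\ip{Q(K)}{K+3K'}+\ip{Q(K')}{3K+K'}.\label{eq_tri}
\end{gather}
Let $K=K_I+K_Z+K_W$ be the decomposition into scalar, traceless Ricci and Weyl parts. Then $\|\Ric(K)\|^2=2(n-1)\|K_I\|^2+(n-2)\|K_Z\|^2$. For $s\in\R$ we consider the quadratic form
\begin{equation}\label{eq_G}
\begin{split}
G_s(K)&=\|\Ric(K)\|^2-2(n-1-s)\|K\|^2=2(s-\sigma)\|K\|^2\\
&=2s\|K_I\|^2-(n-2s)\|K_Z\|^2-2(n-1-s)\|K_W\|^2 .
\end{split}
\end{equation}
Taking $s=0$ shows that $\sigma\geq0$. For $s<n/2$ the form $G_s$ is negative definite on scalar-flat tensors. Hence \eqref{eq_pinched} defines an open convex cone, on which $|\Rm|\leq C(n)R$.

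\begin{proposition}[Reaction inequality]\label{prop_reaction}
Let $K$ be an algebraic curvature tensor with $R>0$ and $\sigma\leq n/100$. Then $\ip{K}{\Ric\wedge\Ric}>0$ and
\[
E(K):=\ip{K}{\Ric\wedge\Ric}-(n-1-\sigma)\ip{Q(K)}{K}\geq 0 .
\]
If $E(K)=0$, then $\sigma$ is an integer $j$ and $K$ is the curvature tensor of a round $\R^j\times S^{n-j}$.
\end{proposition}

\begin{proof}
Let $d=n-\sigma$, and scale $K$ so that $R=d(d-1)$. We set
\[
T=\frac{\Ric(K)}{d-1},\qquad P=\id-T,\qquad N=T^2-T,\qquad B=T\wedge T,\qquad D=K-B .
\]
Then $\tr T=d$ and $\Ric(D)=N$. If $N$ and $D$ vanish, then $T$ is a projection of rank $d$ and $K$ is the curvature tensor of a cylinder. We abbreviate
\[
p=\tr T^2,\qquad a=\tr N=p-d,\qquad b=\tr(NT),\qquad q_i=\tr(N^2T^i).
\]
The definition of $\sigma$ now reads $2\|K\|^2=(d-1)p$.

We first derive an exact formula for $E$. In an eigenbasis of $T$ one finds
\[
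Q(B)=pB-2T^3\wedge T+T^2\wedge T^2=(d-1+a)B+Y,\qquad Y:=N\wedge N-2NT\wedge T .
\]
Together with \eqref{eq_tri} this gives
\[
\frac{E}{d-1}=-a\|B\|^2-(2d-2+3a)\ip BD-\ip YB-3\ip YD-\ip{Q(D)}{3B+D}.
\]
The terms on the right are evaluated by
\begin{align*}
2\|B\|^2&=(d-1+a)p-2b-q_0,\\
4\ip BD&=-ap+2b+q_0-2\|D\|^2,\\
\ip YB&=\tfrac12b^2+q_1+\tfrac12q_2-(d-1+a)(b+q_0),\\
\ip YD+\ip{Q(D)}B&=\tfrac12q_0-q_1+\ip{N\wedge N-2NP\wedge P}{D}+\ip{Q(D)}{P\wedge P}.
\end{align*}
The first and third lines follow from $2\ip{A\wedge A'}{B}=\tr(AT)\tr(A'T)-\tr(AA'T^2)$, valid for polynomials $A,A'$ in $T$. The second line follows from the first and from $2\|B+D\|^2=(d-1)p$. For the fourth, substitute $T=\id-P$ and use \eqref{eq_traces}. Collecting terms, we obtain
\begin{equation}\label{eq_identity}
\begin{split}
\frac{E}{d-1}={}&\big(d-1+\tfrac32a\big)\big(\|D\|^2+\tfrac12\|N\|^2\big)+\tfrac14pa^2+\tfrac12b(a-b)-\tr\big(N^2(P+\tfrac12P^2)\big)\\
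&-3\ip{N\wedge N-2NP\wedge P}{D}-\ip{Q(D)}{3P\wedge P+D}.
\end{split}
\end{equation}

We next show that the first term dominates. Let $m=n/100\geq\max\{\sigma,1\}$. By \eqref{eq_G},
\begin{equation}\label{eq_casimir}
\sigma\|K\|^2=\tfrac n2\|K_Z\|^2+(n-1)\|K_W\|^2 .
\end{equation}
Since $(n-2)\|K_Z\|^2=(d-1)^2(p-d^2/n)$ and $n(d-1)\geq(n-2)d$, this implies $\sigma p\geq d(p-d^2/n)$. Equivalently $a\leq d\sigma^2/(d^2-\sigma^2)$, so $a\leq\sigma/98$. As $\|P\|^2=\sigma+a$ and $N=P^2-P$, we get
\[
a\geq-m,\qquad 98m\leq p\leq n,\qquad \|P\|^2\leq1.02m,\qquad\|P\|\leq 1.01m,\qquad\|N\|\leq2.03m .
\]
Equation \eqref{eq_casimir} also gives $\|K_W\|^2\leq\sigma n/2\leq 50m^2$. Since $D_W=K_W-(P\wedge P)_W$ and $\|D-D_W\|\leq\|N\|/\sqrt{n-2}$, it follows that $\|D\|\leq8.4m$. Using \eqref{eq_norms} and $a-b=\ip NP$, we can now estimate
\begin{align*}
d-1+\tfrac32a&\geq 96m,\\
\tfrac14pa^2+\tfrac12b(a-b)&\geq-\tfrac34(a-b)^2\geq-m\|N\|^2,\\
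\tr\big(N^2(P+\tfrac12P^2)\big)&\leq2m\|N\|^2,\\
3\ip{N\wedge N-2NP\wedge P}{D}&\leq 7m\big(\|N\|^2+\|D\|^2\big),\\
\ip{Q(D)}{3P\wedge P+D}&\leq58m\|D\|^2 .
\end{align*}
Thus \eqref{eq_identity} is at least $30m(\|D\|^2+\|N\|^2)$, which proves the inequality and its equality case. Finally, $\ip KB\geq\|K\|(\|K\|-\|D\|)>0$, because $\|K\|\geq 69m$.
\end{proof}

\begin{proposition}[Maximum principle]\label{prop_mp}
On a Ricci flow with $R>0$ and $\sigma\leq n/100$,
\begin{equation}\label{eq_mp}
\Box\sigma\leq 2\ip{\nabla\log(|\Rm|^2/R)}{\nabla\sigma}.
\end{equation}
If $\sigma$ attains its maximum over a connected backward parabolic neighborhood at an interior point of the final time slice, then this maximum is an integer $j$, and on this neighborhood the flow is locally isometric to a round shrinking $\R^j\times S^{n-j}$.
\end{proposition}

\begin{proof}
For constant $s$ we have
\begin{equation}\label{eq_boxG}
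\Box G_s(\Rm)=-2\sum_iG_s(\nabla_i\Rm)+8\ip{\Rm}{\Ric\wedge\Ric}-8(n-1-s)\ip{Q(\Rm)}{\Rm}.
\end{equation}
Fix a point, let $s$ be the value of $\sigma$ there, and put $h=2\|\Rm\|^2$, so that $G_s(\Rm)=h(s-\sigma)$. At this point the left hand side of \eqref{eq_boxG} is $-h\Box\sigma+2\ip{\nabla h}{\nabla\sigma}$. The tensors $X_i=R\,\nabla_i(\Rm/R)$ are scalar-flat, and at this point $G_s(\nabla_i\Rm)=G_s(X_i)-h\,\nabla_i\log R\,\nabla_i\sigma$. Therefore
\[
\Box\sigma=2\ip{\nabla\log(h/R)}{\nabla\sigma}+\frac2h\sum_iG_\sigma(X_i)-\frac8hE(\Rm).
\]
The last two terms are nonpositive, which gives \eqref{eq_mp}.

In the situation of the second assertion, $\sigma$ is constant by the strong maximum principle. Hence $E=0$ and $X_i=0$. So $\Rm/R$ is parallel, and it is the curvature tensor of a cylinder. The contracted Bianchi identity becomes $\Ric(\nabla R)=\frac12R\,\nabla R$. The eigenvalues of $\Ric/R$ are $0$ and $1/(n-j)$, so $\nabla R=0$ and the metrics are locally symmetric.
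\end{proof}

We turn to the surgery. For $0\leq j\leq k$, let $z$ be the coordinate on $\R^j$, let $g_S$ be the unit metric on $S^{n-j}$, and let
\[
\bar g(t)=dz^2+\big(1-2(n-j-1)t\big)g_S,\qquad \bar g=\bar g(0).
\]

\begin{definition}[Necks]
A \emph{$\delta$-neck} of index $j$ and radius $r$ in a Riemannian orbifold $(M,g)$ is an open embedding of $(\{|z|<\delta^{-1}\}\times S^{n-j})/\Gamma$ into $M$, where $\Gamma\subset O(j)\times O(n-j+1)$ is finite, such that the pullback of $r^{-2}g$ is $\delta$-close to $\bar g$ in $C^4(\bar g)$.
\end{definition}

A neck of index $0$ is a connected component, and surgery on it means discarding it. For $j\geq1$ we need a cap. Fix a smooth concave function $\psi:[0,\infty)\to[0,\pi/2]$ that is linear near $0$ with $\psi(0)=0$, strictly increasing on an interval $[0,u_0]$, and equal to $\pi/2$ afterwards. Let $\varphi(u)=\int_0^u\cos\psi$. After rescaling the variable, we may assume $\varphi(u_0)=1$. The function $\nu=\sin\psi/\varphi$ satisfies
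\begin{equation}\label{eq_cap}
0\leq\psi'\leq\nu,\qquad \nu\geq1 .
\end{equation}
Indeed, $\sin\psi=\int_0^u\psi'\cos\psi\geq\psi'\varphi$ by concavity, and hence $\nu'=(\psi'-\nu)\cos\psi/\varphi\leq0$. Fix also a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,u_0/3]$ and $\chi=1$ on $[u_0/2,\infty)$.

\begin{definition}[Surgery]\label{def_surgery}
Let $L>u_0$ be the constant fixed in Lemma \ref{lem_surgery} below. Consider a $\delta$-neck of index $j\geq1$, rescaled to radius $1$, and put $u=|z|-L$. \emph{Surgery} consists of removing $\{u\leq0\}$, replacing the metric on $\{u>0\}$ by
\[
g^+=du^2+\big(L+u\chi(u)\big)^2g_{S^{j-1}}+\varphi(u)^2g_S+\chi(u)(g-\bar g),
\]
and taking the completion.
\end{definition}

The metric $g^+$ is $\Gamma$-invariant and agrees with $g$ for $u\geq u_0$. On the cover it extends smoothly over the set of \emph{tips} $S^{j-1}\times\{0\}\subset S^{j-1}\times\R^{n-j+1}$. Thus surgery replaces the closed set $\{|z|\leq2L\}\cong(D^j\times S^{n-j})/\Gamma$ by a copy of $(S^{j-1}\times D^{n-j+1})/\Gamma$. We call these the \emph{old region} and the \emph{new region}, and we identify their complements. For $j=0$ the new region is empty.

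\begin{lemma}[Properties of surgery]\label{lem_surgery}
There are constants $L\geq 10$, $C_0\geq n^2$ and $c_0>0$, depending only on $n$, such that the following holds for surgery on a $\delta$-neck of index $j$ and radius $r$, provided $\delta$ is small enough.
\begin{enumerate}[(a)]
\item On the modified neck, $1\leq r^2R\leq C_0$ and $r^{2+l}|\nabla^l\Rm|\leq C_0$ for $l\leq2$.
\item At each point of the new region, either $\sigma(g^+)\leq j-c_0$, or $u>0$ and $\sigma(g^+)\leq\sigma(g)$. In particular, $\sigma(g^+)\leq j+\frac12$.
\item At the tips, $\sigma(g^+)\leq j-\frac12$. Every point of the new region is joined to a tip by a path of length at most $C_0r$ in the new region.
\item The volume drops by at least $c_0r^n/|\Gamma|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $j\geq1$ and $r=1$. Let $d=n-j$. As $L\to\infty$ and $\delta\to0$, the metric $g^+$ converges locally in $C^4$ to the product of $\R^{j-1}$ with $du^2+\varphi^2g_S$. The latter has sectional curvatures $\nu^2$ on planes tangent to the spheres and $\eps\nu^2$ on radial planes, where $\eps=\psi'/\nu\in[0,1]$ by \eqref{eq_cap}. For this product,
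\begin{equation}\label{eq_model}
\sigma=n-1-\frac{(d-1+\eps)^2+d\eps^2}{d-1+2\eps^2}=j-\frac{2(d-1)\eps-(d-3)\eps^2}{d-1+2\eps^2}\leq j-\eps .
\end{equation}

Consider first points where $u$ is slightly less than $u_0$. There $g^+=g-fg_S$ with $f=1-\varphi^2$. By concavity $\cos\psi\leq\frac\pi2-\psi\leq(u_0-u)\psi'$. Hence $f''>0$ and $f+|f'|=o(f'')$ as $u\nearrow u_0$. So the $2$-jet of $fg_S$ with respect to $\bar g$ consists of the second derivative $f''du^2\otimes g_S$ and of terms that are $o(f'')$, uniformly in $L$. Now $\sigma$ is a smooth function of the $2$-jet of the metric. By \eqref{eq_model}, its derivative at $\bar g$ in the direction $-du^2\otimes g_S$ is $-1$. The mean value theorem gives
\[
\sigma(g^+)-\sigma(g)=-\big(1+O(\delta)+o(1)\big)f'' .
\]
Thus there is $u_1<u_0$ such that $\sigma(g^+)\leq\sigma(g)$ on $\{u\geq u_1\}$, for all large $L$ and small $\delta$.

On $[0,u_1]$ the function $\eps$ has a positive lower bound, and $\eps(0)=1$. So (a), (b) and (c) follow from \eqref{eq_cap} and \eqref{eq_model}, if we take $L$ large and then $\delta$ small. For (d), note that on the cover $\{u\leq0\}$ has volume comparable to $L^j$, whereas $\{0<u<u_0\}$ has volume $O(L^{j-1})$ in either metric.
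\end{proof}

\section{Flowing pinched metrics to extinction}\label{sec_flow}

We can now define our flows. Fix $\delta>0$ and scales $r_0<r_1<\dots<r_k<r_{k+1}=1$. We call the scales \emph{$\theta$-separated} if $r_j\leq\theta r_{j+1}$ for $0\leq j\leq k$.

\begin{definition}[Ricci flow with surgery]
A \emph{Ricci flow with surgery} is a finite sequence of Ricci flows $(M^i,g^i(t))_{t\in[t_{i-1},t_i]}$ on closed, possibly disconnected or empty orbifolds, with $0=t_0\leq t_1\leq\dots$. Each $(M^{i+1},g^{i+1}(t_i))$ arises from $(M^i,g^i(t_i))$ by surgery on one strong $\delta$-neck of some index $j\leq k$ and of radius $r_j$.

Here we use the following terms. The \emph{slices} $(M^i,g^i(t))$ are ordered by $i$ and then by $t$, and a \emph{point} of the flow is a point of a slice. A subset of a slice at time $t$ is \emph{unscathed for time $T$} if $T\leq t$ and if its points can be followed back through all earlier slices of time at least $t-T$ without meeting a new region. A $\delta$-neck of radius $r$ at time $t$ is \emph{strong} if it is unscathed for time $\delta^{-1}r^2$, and if the pullback of $r^{-2}g(t+r^2s)$ is $\delta$-close to $\bar g(s)$ in $C^4(\bar g)$ for all $s\in[-\delta^{-1},0]$.

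The flow is \emph{greedy} if for all $i$, all $j\leq k$ and all $t\in[t_{i-1},t_i)$, the slice $(M^i,g^i(t))$ contains no strong $\delta/2$-neck of index $j$ and radius $r_j$.
\end{definition}

This section is devoted to the following existence theorem.

\begin{theorem}\label{thm_flow}
Let $(M,g_0)$ be a closed $k$-pinched $n$-manifold. For every sufficiently small $\delta>0$ there is a $\theta>0$ such that, for any $\theta$-separated scales, there is a Ricci flow with surgery that starts at $(M,g_0)$ and ends with the empty set. It is $k$-pinched and satisfies $R<4C_0r_0^{-2}$ throughout.
\end{theorem}

The proof has four steps. In the first three we consider an arbitrary flow with surgery starting at $(M,g_0)$, with $\theta^2\leq1/(20C_0)$. Constants $c$ and $C$ may depend on $n$ and $g_0$, but never on $\delta$, on the scales, or on the number of surgeries.

\subsection*{Step 1: Pinching and derivative estimates}
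By Proposition \ref{prop_mp} and Lemma \ref{lem_surgery}, there is an $\eta_{k+1}>0$, depending only on $g_0$, such that everywhere
\begin{equation}\label{eq_start}
R>0,\qquad \sigma\leq k+1-\eta_{k+1}.
\end{equation}

\begin{lemma}[Derivative estimates]\label{lem_deriv}
We have $|\nabla\Rm|\leq CR^{3/2}$ and $|\nabla^2\Rm|\leq CR^2$. Consequently,
\begin{equation}\label{eq_deriv}
|\nabla R^{-1/2}|+|\partial_tR^{-1}|+R^{-1/2}|\nabla\sigma|+R^{-1}|\partial_t\sigma|\leq C .
\end{equation}
\end{lemma}

\begin{proof}
Let $G=G_{n/10}(\Rm)$. By \eqref{eq_G} and \eqref{eq_start} we have $G\geq cR^2$. The traceless Ricci tensor $Z$ satisfies $\operatorname{div}Z=\frac{n-2}{2n}\nabla R$ and $|\operatorname{div}Z|^2\leq n|\nabla Z|^2$. Hence
\[
\|\nabla\Rm_Z\|^2\geq\tfrac{(n-1)(n-2)}{2n^2}\|\nabla\Rm_I\|^2\geq\tfrac13\|\nabla\Rm_I\|^2,
\]
and \eqref{eq_G} yields $-\sum_iG_{n/10}(\nabla_i\Rm)\geq c|\nabla\Rm|^2$. By Proposition \ref{prop_reaction}, the reaction terms in \eqref{eq_boxG} are at least $8\frac{n/10-\sigma}{n-1-\sigma}\ip{\Rm}{\Ric\wedge\Ric}\geq cR^3$. Thus
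\[
\Box G\geq c\big(|\nabla\Rm|^2+R^3\big).
\]

Let $F_l=R^{-l}|\nabla^l\Rm|^2$. From $\Box|\nabla\Rm|^2\leq-2|\nabla^2\Rm|^2+CR|\nabla\Rm|^2$ and $\Box R\geq0$ we get
\[
\Box F_1\leq-\frac2R\Big(|\nabla^2\Rm|-\frac{|\nabla R||\nabla\Rm|}{R}\Big)^2+C|\nabla\Rm|^2 .
\]
So for a large constant $A$ the function $F_1-AG$ is a subsolution of the heat equation. Increasing $A$, it is nonpositive initially and, by Lemma \ref{lem_surgery}(a), on every new region. Hence it stays nonpositive, which is the first estimate.

Given the first estimate, the last display implies $\Box F_1\leq-RF_2+CR^3$. Likewise
\[
\Box|\nabla^2\Rm|^2\leq-2|\nabla^3\Rm|^2+CR|\nabla^2\Rm|^2+C|\nabla\Rm|^2|\nabla^2\Rm|
\]
implies $\Box F_2\leq C(RF_2+R^3)$. The same argument, applied to $F_2+A'F_1-A''G$ with $A''\gg A'\gg1$, gives the second estimate.
\end{proof}

We call a point $X$ \emph{$\rho$-old} if the ball of radius $\rho R(X)^{-1/2}$ around $X$ in its slice is unscathed for time $\rho^2/R(X)$. In this case we denote the resulting backward parabolic neighborhood by $\mathcal P(X,\rho)$. There is a $\rho_0>0$ such that for $\rho\leq\rho_0$ the scalar curvature on $\mathcal P(X,\rho)$ is within a factor $2$ of $R(X)$, by \eqref{eq_deriv}.

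The smooth flow of $g_0$ has bounded curvature for a definite time, during which no surgery occurs if $\theta$ is small. So there is a constant $R_*$ such that every point with $R\geq R_*$ occurs at a time $t\geq1/R$.

\begin{lemma}[Points near a recent surgery]\label{lem_young}
After decreasing $\rho_0$, the following holds for $\rho\leq\rho_0$. Suppose that $R(X)\geq R_*$ and that $X$ is not $\rho$-old. Then there is a surgery, of some index $i\geq1$, such that
\begin{enumerate}[(a)]
\item its new region contains a point $Y$ with $\frac12\leq R(Y)/R(X)\leq2$ and $|\sigma(Y)-\sigma(X)|\leq C\rho$;
\item the slice of $X$ contains a point with $\sigma\leq i-\frac14$ at distance at most $CR(X)^{-1/2}$ from $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Follow the ball around $X$ backwards until one of its points $Y$ first lies in a new region. Integrating \eqref{eq_deriv} gives (a). By Lemma \ref{lem_surgery}(a), the time elapsed since this surgery is at most $2\rho^2r_i^2$.

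We claim that the whole new region can be followed forward to the slice of $X$. As long as it can be followed, it satisfies $\frac12\leq r_i^2R\leq2C_0$, by \eqref{eq_deriv}. The first surgery whose old region meets it must therefore have index $i$ as well, since the scales are separated. But then the neck of that surgery is not unscathed for time $\delta^{-1}r_i^2$, so it is not strong. This proves the claim. Now (b) follows from Lemma \ref{lem_surgery}(c), since lengths have changed by a bounded factor and $\sigma$ has changed by at most $C\rho^2$.
\end{proof}

\subsection*{Step 2: Noncollapsing}
For $\tau>0$ and a function $w$ with $\int w^2=1$, Perelman's entropy is
\[
\W(w,\tau)=\int\big(4\tau|\nabla w|^2+\tau Rw^2-w^2\log w^2\big)-\frac n2\log(4\pi\tau)-n .
\]
It is nondecreasing along a Ricci flow if $\partial_t\tau=-1$ and $w^2$ solves the conjugate heat equation \cite{P1}. In that situation $\frac d{dt}\int Vw^2=\int(\Box V)w^2$ for any function $V$. Hence
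\[
\mu_V=\inf_w\Big(\W(w,\tau)+\int Vw^2\Big)
\]
has the following property between surgeries:
\begin{equation}\label{eq_mono}
\Box V\geq-e(t)\quad\Longrightarrow\quad\mu_V(t')\geq\mu_V(t)-\int_t^{t'}e\qquad\text{for } t\leq t' .
\end{equation}
We also recall that, by Jensen's inequality, a Sobolev inequality $\|w\|^2_{L^{2n/(n-2)}}\leq C\int(4|\nabla w|^2+Rw^2)$ implies a lower bound for $\W(w,\tau)$ that is independent of $\tau$.

We label the surgeries by $\alpha$, and write $j_\alpha$, $r_\alpha$, $t_\alpha$ and $\Gamma_\alpha$ for their indices, radii, times and groups.

\begin{lemma}[Entropy through surgeries]\label{lem_entropy}
There is a constant $C_1$ such that on every slice, for all $\tau_*>0$ and all $w$ with $\int w^2=1$,
\begin{equation}\label{eq_entropy}
\W(w,\tau_*)+C_1\tau_*\int Rw^2\geq\min\Big\{0,\ \min_\alpha\big(\tau_*r_\alpha^{-2}-\log|\Gamma_\alpha|\big)\Big\}-C_1 .
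\end{equation}
\end{lemma}

\begin{proof}
Stop the flow at the given slice, say at time $t_*$, and let $\tau=\tau_*+t_*-t$. We construct a potential $V=V_1-V_2$. The part $V_2$ will pay for cutting off test functions at the surgeries, and the part $V_1$ will pay for $V_2$.

For each surgery with $j_\alpha\geq1$, let $U_\alpha$ be the part $\{|z|<5L\}$ of its strong neck, in the slices before the surgery with $t>t_\alpha-r_\alpha^2$. Let $U_\alpha^+$ be what replaces $\{|z|<5L\}$ in the slice right after the surgery. On both sets $1\leq r_\alpha^2R\leq C_0$.

The sets $U_\alpha\cup U_\alpha^+$ are pairwise disjoint. Indeed, if two of them meet, then the two surgeries have the same index, since the scales are separated. For small $\delta$, the neck of the later one, followed back for time at most $r_\alpha^2$, would then contain points of the old or new region of the earlier one. This is impossible for a strong neck.

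Choose functions $\beta_\alpha\geq0$ of $|z|$ and $t$, supported in $U_\alpha$, equal to $1$ on $\{|z|\leq4L\}$ at time $t_\alpha$, and with $|\Box\beta_\alpha|\leq Cr_\alpha^{-2}$. After the surgery we set $\beta_\alpha=0$. Let
\[
V_2=\sum_\alpha\tau(t_\alpha)r_\alpha^{-2}\beta_\alpha .
\]
Then $\Box V_2\leq C\tau r_\alpha^{-4}$ on $U_\alpha$, and $V_2=0$ outside these sets.

By Lemma \ref{lem_deriv} we can fix $\gamma\in(0,1)$ with $\gamma|\nabla R|^2\leq R^3/n$. Let $y_j=r_j^2R/(1+r_j^2R)$. The function $\phi(x)=(x/(1+x))^{1+\gamma}$ satisfies $x\phi''\leq\gamma\phi'$, so
\[
\Box y_j^{1+\gamma}\geq r_j^2\,\phi'(r_j^2R)\Big(2|\Ric|^2-\gamma\frac{|\nabla R|^2}R\Big)\geq\frac1nr_j^{-2}y_j^{2+\gamma}.
\]
Distinguishing whether or not $y_j\geq2nr_j^2/\tau$, we infer
\[
\Box\big(\tau r_j^{-2}y_j^{1+\gamma}\big)\geq\frac1{2n}\tau r_j^{-4}y_j^{2+\gamma}-e_j,\qquad e_j:=r_j^{-2}\min\{1,2nr_j^2/\tau\}^{1+\gamma}.
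\]
Crucially, $\int_0^\infty e_j\,d\tau\leq C$ independently of $r_j$. Let
\[
V_1=A\sum_{j=1}^k\tau r_j^{-2}y_j^{1+\gamma}.
\]
Since $y_{j_\alpha}\geq\frac12$ on $U_\alpha\cup U_\alpha^+$, we can fix the constant $A$ so large that
\begin{equation}\label{eq_V}
\Box V\geq-A\sum_je_j\ \text{ everywhere},\qquad V\geq2\tau r_\alpha^{-2}\ \text{ on }U_\alpha^+ .
\end{equation}
Moreover, $V\geq0$ at $t=0$, and $V\leq kA\tau R$ everywhere.

We now compare the values $\mu_V^-$ and $\mu_V^+$ before and after a surgery $\alpha$. If $j_\alpha=0$, then $\mu_V^+\geq\mu_V^-$. Otherwise, choose smooth functions with $\chi_1^2+\chi_2^2=1$ on the slice after the surgery, such that $\chi_1=0$ on the new region, $\chi_2=0$ outside $\{|z|<4L\}$, and
\[
\zeta:=4\tau\big(|\nabla\chi_1|^2+|\nabla\chi_2|^2\big)\leq\tau r_\alpha^{-2}.
\]
Given $w$, let $m_i=\int\chi_i^2w^2$ and $w_i=m_i^{-1/2}\chi_iw$, omitting a term if $m_i=0$. Then $w^2=\sum m_iw_i^2$ and $4\tau|\nabla w|^2=4\tau\sum m_i|\nabla w_i|^2-\zeta w^2$. By concavity of $-x\log x$,
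\begin{equation}\label{eq_ims}
\W(w,\tau)+\int V^+w^2\geq\sum_{i=1}^2m_i\Big(\W(w_i,\tau)+\int(V^+-\zeta)w_i^2\Big).
\end{equation}
On the support of $w_1$ the metric is unchanged, and $V^+-\zeta\geq V^+-\tau r_\alpha^{-2}\beta_\alpha=V^-$. So the first bracket in \eqref{eq_ims} is at least $\mu_V^-$.

The function $w_2$ is supported in $U_\alpha^+$. After scaling, the $\Gamma_\alpha$-cover of this set is close to a fixed precompact model and has $R\geq1$, so it satisfies a uniform Sobolev inequality. Lifting $w_2$ to the cover and normalizing it raises $\W$ by $\log|\Gamma_\alpha|$. Hence $\W(w_2,\tau)\geq-\log|\Gamma_\alpha|-C$. With \eqref{eq_V} and $\tau\geq\tau_*$ we obtain
\[
\mu_V^+\geq\min\big\{\mu_V^-,\ \tau_*r_\alpha^{-2}-\log|\Gamma_\alpha|-C\big\}.
\]

Finally, $\mu_V(0)\geq-C$ by the Sobolev inequality of $g_0$, which has $R>0$. By \eqref{eq_mono} and \eqref{eq_V}, the losses between surgeries add up to at most $C$. Since $V\leq kA\tau R$, this proves \eqref{eq_entropy}.
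\end{proof}

\begin{proposition}[Noncollapsing]\label{prop_kappa}
If $\delta$ is small enough, then $|\Gamma_\alpha|\leq C$ for all surgeries, and at every point $X$ we have
\begin{equation}\label{eq_kappa}
\Vol B\big(X,R(X)^{-1/2}\big)\geq cR(X)^{-n/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Lambda\geq1$, and suppose that $\delta$ is small in terms of $\Lambda$. At time $t_\alpha-\Lambda r_\alpha^2$, the strong neck of $\alpha$ is close to a quotient of a cylinder of radius comparable to $\sqrt\Lambda r_\alpha$. Take $\tau_*=\Lambda r_\alpha^2$, and let $w$ be a normalized standard bump function of $|z|/\sqrt\Lambda$ on this neck. By scale invariance, the left hand side of \eqref{eq_entropy} is at most $C_2-\log|\Gamma_\alpha|$, where $C_2>0$ does not depend on $\Lambda$.

Now set $A=C_1+C_2+1$ and $\Lambda=(k+1)A$, and choose $\alpha$ to maximize $\log|\Gamma_\alpha|+Aj_\alpha$. Let $\alpha'$ be any surgery. If $j_{\alpha'}>j_\alpha$, then $\log|\Gamma_{\alpha'}|\leq\log|\Gamma_\alpha|-A$. If $j_{\alpha'}\leq j_\alpha$, then $\log|\Gamma_{\alpha'}|\leq\log|\Gamma_\alpha|+kA$ and $\tau_*r_{\alpha'}^{-2}\geq\Lambda$. In both cases $\tau_*r_{\alpha'}^{-2}-\log|\Gamma_{\alpha'}|\geq A-\log|\Gamma_\alpha|$. So Lemma \ref{lem_entropy} gives
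\[
C_1+C_2-\log|\Gamma_\alpha|\geq\min\{0,\ A-\log|\Gamma_\alpha|\}.
\]
By the choice of $A$, this forces $\log|\Gamma_\alpha|\leq C_1+C_2$. Hence $\log|\Gamma_{\alpha'}|\leq(k+1)A$ for all $\alpha'$.

The right hand side of \eqref{eq_entropy} is therefore bounded below. Let $\ell=\rho_0R(X)^{-1/2}$ and $\tau_*=\ell^2$, and let $w$ be a normalized standard cutoff function on $B(X,\ell)$. On this ball $|\Rm|\leq C\ell^{-2}$. By volume comparison and Jensen's inequality, the left hand side of \eqref{eq_entropy} is at most $C+\log(\ell^{-n}\Vol B(X,\ell))$. This gives \eqref{eq_kappa}.
\end{proof}

\subsection*{Step 3: Lowering $\sigma$ by downward induction}
From now on $\delta$ is fixed, small enough for the previous steps. For $0\leq j\leq k+1$, let $\mathcal I_j$ be the following assertion: there are $\eta_j,\theta_j>0$ such that every greedy flow starting at $(M,g_0)$ with $\theta_j$-separated scales satisfies
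\begin{equation}\label{eq_Ij}
\sigma\leq j-\eta_j\qquad\text{wherever}\qquad R\geq4C_0r_j^{-2}.
\end{equation}
By \eqref{eq_start}, $\mathcal I_{k+1}$ is true.

\begin{claim}\label{claim_ind}
For $0\leq j\leq k$, the assertion $\mathcal I_{j+1}$ implies $\mathcal I_j$.
\end{claim}

\begin{proof}
It suffices to find $\eta_j\in(0,\frac12)$ and $\theta_j>0$ such that $\sigma\leq j-\eta_j$ at all points with $R=4C_0r_j^{-2}$. Indeed, the set $\{R\geq4C_0r_j^{-2}\}$ is initially empty. By Lemma \ref{lem_surgery}, new regions of index at least $j$ do not meet it, and new regions of smaller index have $\sigma\leq j-\frac12$. So \eqref{eq_Ij} follows by applying the maximum principle to \eqref{eq_mp} on this set.

Suppose that no such constants exist. Then there is a sequence of greedy flows, indexed by $m$, with $\frac1m$-separated scales and with points $X_m$ such that
\[
R(X_m)=4C_0r_j^{-2},\qquad \liminf\sigma(X_m)\geq j .
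\]
Here and below, the scales depend on $m$. We call a sequence of points $Y_m$ in these flows, or in a subsequence of them, \emph{high} if $r_{j+1}^2R(Y_m)\to\infty$. The sequence $X_m$ is high.

\smallskip
\emph{(i) High sequences satisfy $\limsup\sigma\leq j$.} Let $\sigma_*$ be the supremum of $\limsup\sigma(Y_m)$ over all high sequences. By $\mathcal I_{j+1}$ we have $j\leq\sigma_*<j+1$. By a diagonal argument there is a high sequence with $\sigma(Y_m)\to\sigma_*$.

We may assume that the $Y_m$ are $\rho$-old for a fixed $\rho>0$. If this fails for every subsequence, then Lemma \ref{lem_young}(a), applied with $\rho\to0$, lets us take $Y_m$ in a new region. Its index is at most $j$, because the sequence is high. As $\sigma_*\geq j$, the second alternative of Lemma \ref{lem_surgery}(b) holds for large $m$. We replace $Y_m$ by the corresponding point before the surgery. This does not decrease $\sigma$ and keeps the sequence high. The new points lie well inside strong necks, so they are $\rho_0$-old.

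Rescale so that $R(Y_m)=1$, and pull back the flow on $\mathcal P(Y_m,\rho/2)$ to a Euclidean ball by the orbifold exponential map at $Y_m$. By Shi's estimates, a subsequence converges smoothly to a Ricci flow. Every point of the limit comes from a high sequence. Thus $\sigma\leq\sigma_*$ on the limit, with equality at the center at the final time. By Proposition \ref{prop_mp}, $\sigma_*$ is an integer, and so $\sigma_*=j$.

The same limit argument now applies to every subsequence of any high sequence of $\rho_0$-old points $Y_m$ with $\sigma(Y_m)\to j$. It shows that, uniformly on $\mathcal P(Y_m,\rho_0/2)$,
\begin{equation}\label{eq_local}
\sigma\to j,\qquad R^{-3}E(\Rm)\to0,\qquad R^{-1-l/2}|\nabla^l\Rm|\to0\quad\text{for all } l\geq1 .
\end{equation}

\smallskip
\emph{(ii) The past of $X_m$ is cylindrical and unscathed.} Rescale so that $r_j=1$, and shift time so that $X_m$ lies at $t=0$. Let
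\[
\bar R(t)=\Big(\frac1{4C_0}-\frac{2t}{n-j}\Big)^{-1},
\]
which is the scalar curvature of a shrinking $\R^j\times S^{n-j}$. We prove the following statement for every $T\geq0$.
\begin{quote}
For each $A<\infty$ and large $m$, the ball $B(X_m,A)$ can be followed back to a slice at time $-T$ without crossing a new region. On the resulting set, $\sigma\to j$ and $R\to\bar R(t)$ uniformly.
\end{quote}

We begin with $T=0$. A point with $R$ close to $4C_0$ is $\rho_0$-old. Otherwise Lemma \ref{lem_young}(a) would give a point of a new region with $C_0<R<9C_0$, whereas new regions have either $R\leq C_0$ or $R\geq20C_0$. By (i) we have $\sigma(X_m)\to j$. So \eqref{eq_local} shows that $\sigma\to j$ and $R\to4C_0$ on a ball of definite radius around $X_m$. We can apply the same reasoning to any sequence of points in these balls. After finitely many repetitions we reach any given radius $A$.

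Now suppose that the statement holds for some $T$. Let $Y_m$ be points in the slice at time $-T$ that come from $B(X_m,A)$. We claim that $Y_m$ is $\rho_0$-old for large $m$. If not, consider the surgery given by Lemma \ref{lem_young}. Its index is at most $j$ by part (a), since $Y_m$ is high. By part (b), the slice of $Y_m$ contains a point with $\sigma\leq j-\frac14$ at bounded distance from $Y_m$. The metrics at times $0$ and $-T$ are uniformly equivalent on the sets under consideration, so this point comes from $B(X_m,A')$ for some fixed $A'$. This contradicts the statement for $T$.

Hence \eqref{eq_local} applies to $Y_m$. It gives $\partial_tR=\frac2{n-j}R^2+o(1)$ on $\mathcal P(Y_m,\rho_0/2)$. Since $\bar R\leq4C_0$, the statement follows for $T+\rho_0^2/(32C_0)$, and thus for all $T$. The argument also shows that \eqref{eq_local} holds on all the sets in the statement.

\smallskip
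\emph{(iii) A neck was missed.} We use the orbifold version of Hamilton's compactness theorem \cite{Lu,KL}. It says that pointed Ricci flows, defined on larger and larger parabolic neighborhoods with compact closure, subconverge smoothly to a complete orbifold flow, provided that their curvatures are locally uniformly bounded and the volumes of their unit balls are bounded below. By (ii) and \eqref{eq_kappa}, we obtain a complete ancient limit. By \eqref{eq_local} it is locally isometric to a shrinking cylinder. Complete locally homogeneous orbifolds are global quotients \cite[Ch.~13]{Thurston}. So the limit is a shrinking $(\R^j\times S^{n-j})/\Gamma$ for a discrete group $\Gamma\subset\operatorname{Isom}(\R^j)\times O(n-j+1)$.

The group $\Gamma$ is finite. Indeed, given $l$ distinct elements of $\Gamma$, for very negative $t$ each of them moves the lifted base point by at most $C\bar R(t)^{-1/2}$. So the ball of radius $\bar R(t)^{-1/2}$ in the quotient has volume at most $C\bar R(t)^{-n/2}/l$, and \eqref{eq_kappa} bounds $l$. Being finite, $\Gamma$ fixes a point of $\R^j$, which we take as the origin. Then $\Gamma\subset O(j)\times O(n-j+1)$.

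Since $4C_0>n^2$, the spheres of the limit have radius $1$ at some negative time. For large $m$, the $m$-th flow therefore contains a strong $\delta/2$-neck of index $j$ and radius $r_j$ in every slice at that time. This contradicts greediness.
\end{proof}

By induction, $\mathcal I_0$ holds. Since $\sigma\geq0$, this means that every greedy flow with $\theta_0$-separated scales satisfies
\begin{equation}\label{eq_bound}
R<4C_0r_0^{-2}.
\end{equation}

\subsection*{Step 4: Running the flow}

\begin{proof}[Proof of Theorem \ref{thm_flow}]
Let $\theta=\theta_0$. Starting from $(M,g_0)$, we repeat the following procedure as long as the current slice is nonempty. If it contains a strong $\delta$-neck of some index $j\leq k$ and of radius $r_j$, we perform surgery on one such neck.

Otherwise we run the Ricci flow. Since $R>0$, its scalar curvature would blow up in finite time. By \eqref{eq_bound}, a strong $\delta/2$-neck of some index $j$ and of radius $r_j$ must appear before that. We stop at the infimum of the times at which such a neck exists. By continuity, this slice contains a strong $\delta$-neck of the required kind, and we perform surgery on it.

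The resulting flow is greedy. The volume decreases along the Ricci flow, as $R>0$. By Lemma \ref{lem_surgery}(d) and Proposition \ref{prop_kappa}, it drops by at least $cr_0^n$ at each surgery. So the procedure reaches the empty set after finitely many surgeries. The remaining assertions are \eqref{eq_start} and \eqref{eq_bound}.
\end{proof}

\section{Attaching handles and proof of the main theorem}\label{sec_top}

It remains to construct pinched metrics. For ordinary handles, the next proposition is a special case of Hoelzel's extension \cite{Hoelzel} of the Gromov--Lawson theorem \cite{GL}. We go through their construction in order to cover orbifold handles.

\begin{proposition}\label{prop_gl}
The boundary of every orbifold $k$-handlebody carries a $k$-pinched metric.
\end{proposition}

\begin{proof}
We argue by induction on the number of handles. A handle of index $0$ adds a component $S^n/\Gamma$, on which we use the round metric. Now attach a handle of index $1\leq j\leq k$ to a $k$-pinched boundary $M'$. The new boundary arises from $M'\sqcup S^n/\Gamma$ by deleting tubular neighborhoods of two copies of $\Sigma=S^{j-1}/\Gamma$ and gluing along the normal sphere bundles. By polar decomposition, we may take the identification of the normal bundles to be an equivariant linear isometry. We work equivariantly on the $\Gamma$-covers of the two neighborhoods.

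Let $\mathcal C$ be the open convex cone \eqref{eq_pinched}. It contains the curvature tensor $K_j$ of $\R^j\times S^{n-j}$. Let $N$ be either of the two pieces, and let $r$ be the distance to $\Sigma$. Consider the hypersurface $\{(x,h):(r(x),h)\in\gamma\}\subset N\times\R$. Here $\gamma$ is a plane curve that starts along the axis $h=0$ and has unit tangent $(-\cos\omega,\sin\omega)$. By the Gauss equation, where $r|\omega'|\leq\sin\omega$ the curvature tensor of this hypersurface is
\begin{equation}\label{eq_gauss}
\Rm_{N\times\R}\big|_{\mathrm{tan}}+\frac{\sin^2\omega}{r^2}\Big(K_j+O(r)+O\Big(\frac{r|\omega'|}{\sin\omega}\Big)\Big).
\end{equation}
Fix $\eps>0$ so small that the bracket lies in a compact subset of $\mathcal C$ whenever $r\leq\eps$ and $r|\omega'|\leq\eps\sin\omega$.

Near $r=\eps/2$, bend $\gamma$ to a small angle $\omega_0>0$. By openness, this preserves the pinching and keeps the first term of \eqref{eq_gauss} in $\mathcal C$. Then continue $\gamma$ as a straight line. Along it both terms of \eqref{eq_gauss} lie in $\mathcal C$, and so does their sum. Once $r$ is small enough, the second term dominates the first for all $\omega\in[\omega_0,\pi/2]$. From there we bend according to $r\omega'=\eps\sin\omega$, cutting off $\omega'$ at both ends. This equation keeps $r^\eps\sin\omega$ constant, so $\omega$ reaches $\pi/2$ at a positive radius $r_*$. By scaling the last bend, $r_*$ can be any sufficiently small number.

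We thus obtain $k$-pinched metrics on both pieces, whose ends are products of a half-line with the tube $\{r=r_*\}$. Regard the two tube metrics as metrics on the common unit normal bundle. After scaling by $r_*^{-2}$, they and all their convex combinations converge locally smoothly to $\R^{j-1}\times S^{n-j}$ as $r_*\to0$. So for small $r_*$, a sufficiently slow linear interpolation between them has curvature close to $r_*^{-2}K_j$. It joins the two ends by a $k$-pinched metric.
\end{proof}

We now have all the ingredients for the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm_main}]
Part (a) is Theorem \ref{thm_flow}, and one direction of (b) is Proposition \ref{prop_gl}. For the other, let $M$ be $k$-pinched, and let $M=M^1,\dots,M^l=\emptyset$ be the orbifolds of a flow given by Theorem \ref{thm_flow}. Each $M^i$ is obtained from $M^{i+1}$ by replacing $(S^{j-1}\times D^{n-j+1})/\Gamma$ with $(D^j\times S^{n-j})/\Gamma$, for some $j\leq k$. This is exactly how a boundary changes when an orbifold handle of index $j$ is attached. Reading the flow backwards, we obtain an orbifold $k$-handlebody with boundary $M$.
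\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
Write $M=\partial W$ for an orbifold $k$-handlebody $W$. The rational cohomology of a handle of index $j$ relative to its attaching region is $H^*(D^j,S^{j-1};\mathbb Q)^\Gamma$, which vanishes outside degree $j$. Hence $H^i(W;\mathbb Q)=0$ for $i>k$. Turning the handles upside down gives $H^i(W,M;\mathbb Q)=0$ for $i\leq n-k$. The exact sequence of the pair now yields $b_i(M)=0$ for $k<i<n-k$.

By Chern--Weil theory, the real Pontryagin classes of $M$ are restrictions of those of the orbifold $W$. So they vanish in degrees above $k$. Finally, every finitely presented group is the fundamental group of the boundary of an ordinary $(n+1)$-dimensional handlebody with handles of index at most $2$, and Proposition \ref{prop_gl} applies to this boundary if $k\geq2$.
\end{proof}

\end{document}
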